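\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\sH{\mathsf{H}}
\def\cE{\mathcal{E}}
\def\loc{\mathrm{loc}}
\def\vep{\varepsilon}
\def\pa{\partial}

\begin{document}

\title[Free Boundary Regularity without a Maximum Principle]{Higher Regularity of the Free Boundary in Obstacle Problems without a Maximum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary is smooth near regular points in the obstacle problem for every real classical pseudodifferential operator of order $2s\in(0,4)$ with positive principal symbol. This covers $(-\Delta)^s$ for $1<s<2$ and the Signorini problem for curved, inhomogeneous, anisotropic elastic bodies. For isotropic and weakly anisotropic bodies, we also show that every free boundary point is regular or degenerate.
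\end{abstract}
\maketitle

\section{Introduction and Main Results}

The subject of this paper is the smoothness of free boundaries in obstacle problems that have no comparison principle. For $(-\Delta)^s$ with $0<s<1$, Jhaveri and Neumayer \cite{JN} and Koch, R\"uland, and Shi \cite{KRS} showed that the free boundary is smooth near regular points whenever the obstacle is smooth. We show that this follows from ellipticity alone. In particular, it holds in the problem from which the subject started, that of an elastic body resting on a rigid support.

\subsection{The Problem.}
Let $n\ge2$ and $s\in(0,2)$. Let $P$ be a classical pseudodifferential operator of order $2s$ on an open subset of $\R^n$. We assume that $P$ maps real functions to real functions and that its principal symbol satisfies
\[
p(x,\xi)>0\qquad\text{for }\xi\neq0.
\]
It follows that $p$ is even in $\xi$. The lower order terms are arbitrary.

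A \emph{pair} is an element $U=(v,\mu)$ of $H^s_\loc\times H^{-s}_\loc$. It is \emph{admissible} if
\[
v\ge0,\qquad\mu\ge0,\qquad\langle\mu,\eta v\rangle=0\quad\text{for all }\eta\in C_c^\infty,
\]
and it is a \emph{solution} if, in addition,
\begin{equation}\label{eqn: problem}
Pv-\mu\in C^\infty.
\end{equation}
Since $P$ is pseudolocal, \eqref{eqn: problem} is a local condition. On an open set where one of $v,\mu$ vanishes, the other is smooth. The \emph{free boundary} $\Gamma$ is the set of points that have no neighborhood in which either $v>0$ and $\mu=0$, or $v=0$ and $\mu>0$.

We have three examples in mind.
\begin{enumerate}
\item If $\min\{(-\Delta)^su,\,u-\varphi\}=0$ with $\varphi$ smooth, take $v=u-\varphi$ and $\mu=(-\Delta)^su$. The maximum principle fails for $s>1$.
\item In the Signorini problem of linear elasticity, $v$ is the gap between the body and its support, $\mu$ is the contact pressure, and $s=1/2$. Even for a homogeneous half-space in $\R^3$, the maximum principle holds only if $p$ is a convex function of $\xi$.
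\item Let $W$ be a real interaction kernel whose Fourier transform is positive, smooth, and homogeneous of degree $-2s>-n$. The equilibrium measure $\mu$ in a smooth confining potential $Q$ gives a solution with $p=1/\widehat W$ and $v=W*\mu+Q-\mathrm{const}$.
\end{enumerate}

\subsection{Main Results and Current Literature.}
For a pair $Z=(w,\nu)$, set
\[
Z_{x_0,r}:=\big(w(x_0+r\,\cdot),\,r^{2s}\nu(x_0+r\,\cdot)\big),\qquad
\|Z\|_{x_0,r}:=\|Z_{x_0,r}\|_{H^s(B_1)\times H^{-s}(B_1)}.
\]
Let $\chi_\pm^\lambda(t):=t_\pm^\lambda/\lambda!$, where $\lambda!$ is Euler's factorial, continued analytically in $\lambda$. The \emph{half-space solution} at $x_0$ with unit normal $e$ is
\[
H_e:=\big(\chi_+^{1+s}(x\cdot e),\ p(x_0,e)\,\chi_-^{1-s}(x\cdot e)\big).
\]
Its second component is a locally integrable nonnegative function because $s<2$.

\begin{definition}
A \emph{blow-up} of $U$ at $x_0$ with exponent $\beta$ is a limit in $H^s_\loc\times H^{-s}_\loc$ of $U_{x_0,r_j}/N_j$, where $r_j\to0$ and, for some $C,\rho_0>0$,
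\[
N_j\ge r_j^\beta\qquad\text{and}\qquad\|U\|_{x_0,\rho}\le CN_j(\rho/r_j)^\beta\quad\text{for }r_j\le\rho\le\rho_0.
\]
The point $x_0$ is \emph{regular} if one blow-up with some exponent $\beta<2+s$ is a half-space solution.
\end{definition}

Nonzero blow-ups with exponent $\beta$ exist unless $\|U\|_{x_0,r}=O(r^\beta)$; see Section~\ref{sec: prelim}. Our main result is the following.

\begin{theorem}\label{thm: main}
Let $U=(v,\mu)$ be a solution, and let $x_0$ be a regular point. Then $x_0\in\Gamma$, and near $x_0$ the set $\Gamma$ is a $C^\infty$ hypersurface consisting of regular points. If $d$ is the distance to $\Gamma$, then $\mu=0$ and $v\asymp d^{1+s}$ on one side of $\Gamma$, while $v=0$ and $\mu\asymp d^{1-s}$ on the other.
\end{theorem}

The next two theorems identify regular points. Call $x_0$ \emph{flat} if, for every $\delta>0$ and all small $r$, there is a unit vector $e$ such that, in $B_r(x_0)$, we have $v=0$ where $(x-x_0)\cdot e<-\delta r$ and $\mu=0$ where $(x-x_0)\cdot e>\delta r$.

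\begin{theorem}\label{thm: flat}
If $x_0$ is flat, then either $x_0$ is regular or $\|U\|_{x_0,r}=O(r^\beta)$ for every $\beta<2+s$.
\end{theorem}

For nearly isotropic principal symbols, no hypothesis on the point is needed.

\begin{theorem}\label{thm: dichotomy}
Let $s\in(0,1)$ and $\beta\in(1+s,2)$. There is a neighborhood $\mathcal N$ of the constant function $1$ in $C^\infty(S^{n-1})$ with the following property. Suppose that $x_0\in\Gamma$ and that a multiple of $p(x_0,\cdot)$ lies in $\mathcal N$ in some linear coordinates. Then either $x_0$ is regular or $\|U\|_{x_0,r}=O(r^\beta)$.
\end{theorem}

For $(-\Delta)^s$ with $s<1$, Theorem~\ref{thm: dichotomy} shows that our regular points are those of \cite{CSS}. Theorem~\ref{thm: main} then recovers the result of \cite{JN,KRS} for smooth obstacles.

\begin{corollary}[The Signorini Problem]\label{cor: signorini}
Let $D\subset\R^{n+1}$ be a smooth bounded domain with outer normal $N$. Let the stress $\sigma(u)$ be given by a smooth elasticity tensor that has the usual symmetries and is positive definite on symmetric matrices. Let $F$ and $g$ be smooth, and let $u\in H^1(D;\R^{n+1})$ solve $\operatorname{div}\sigma(u)=F$. Suppose that, on an open part of $\pa D$,
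\[
\sigma(u)N=-\mu N,\qquad v:=g-u\cdot N\ge0,\qquad\mu\ge0,\qquad v\mu=0.
\]
Then Theorems~\ref{thm: main} and \ref{thm: flat} hold there with $s=1/2$. Theorem~\ref{thm: dichotomy} holds at every point where the elasticity tensor is isotropic or sufficiently close to a given isotropic tensor.
\end{corollary}

The existing regularity theory for nonlocal obstacle problems rests on positivity. For the fractional Laplacian, it uses the extension \cite{CS}, Almgren's formula \cite{CSS}, and either the higher order boundary Harnack estimates of \cite{DS,JN} or the hodograph transform \cite{KRS}. For other nonnegative kernels, the dichotomy between regular and degenerate points and the $C^{1,\alpha}$ regularity of $\Gamma$ are proved in \cite{CRS,FRS,RW1,RW2}, and higher regularity is proved in \cite{AR}. These works use convexity of blow-ups, barriers, and boundary Harnack principles.

Much less is known without positivity. Early regularity results for the displacement in Signorini's problem are in \cite{K,Sch}. For the isotropic Lam\'e system with constant coefficients and a flat boundary, Andersson \cite{A} proved optimal regularity and showed that $\Gamma$ is $C^{1,\alpha}$ near nondegenerate points. In that setting, R\"uland and Shi \cite{RS} obtained higher regularity by a reduction to $(-\Delta)^{1/2}$. For $(-\Delta)^s$ with $1<s<2$, the regularity of the solution is studied in \cite{DHP}. To our knowledge, Theorem~\ref{thm: main} is new for anisotropic bodies, for curved isotropic bodies, and for $1<s<2$.

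We stress what is not proved. We do not classify blow-ups for strongly anisotropic symbols or for $s\ge1$. In those cases, there may be points of $\Gamma$ that are neither regular nor degenerate, and we say nothing about them.

Our substitute for comparison is an inequality for two admissible pairs $(v,\mu)$ and $(V,M)$:
\begin{equation}\label{eqn: sign}
\langle\mu-M,\eta^2(v-V)\rangle=-\langle\mu,\eta^2V\rangle-\langle M,\eta^2v\rangle\le0.
\end{equation}
Together with G\aa rding's inequality, the sign in \eqref{eqn: sign} gives strong compactness of normalized differences. The two terms on the right force the limit to solve a linear Wiener--Hopf problem in a half-space. We then expand $U$ to every order at each free boundary point. As $P$ need not satisfy a transmission condition, the expansions may contain logarithms, but this does not affect the smoothness of $\Gamma$.

Several of these ideas have precedents. Linearization about the half-space solution in an integral norm is due to Andersson \cite{A}. Inequalities like \eqref{eqn: sign} are used in \cite{FS,SY}. Pointwise expansions at a slit follow \cite{DS,JN}, the blow-up of best approximations follows \cite{RoSe}, and the linear half-space theory goes back to \cite{E}; see also \cite{G}.

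\subsection{Organization}
Section~\ref{sec: prelim} fixes notation and proves a compactness lemma. We linearize the problem in Section~\ref{sec: linear} and build approximate solutions in Section~\ref{sec: approx}. Section~\ref{sec: low} gives a first expansion at regular points, and Section~\ref{sec: high} raises its order. The Liouville theorem on which these sections rely is proved in Section~\ref{sec: liouville}. The main results are proved in Section~\ref{sec: proofs}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Notation and Terminology}
We write $x=(x',x_n)$ and denote balls in $\R^{n-1}$ by $B'_r$. We abbreviate $Z_r:=Z_{0,r}$ and $\|Z\|_r:=\|Z\|_{0,r}$. For a single distribution $F$ in the role of a second component, we set $F_r:=r^{2s}F(r\,\cdot)$. A pair is \emph{homogeneous of degree $d$} if $Z_r=r^dZ$. Convergence of pairs, weak or strong, refers to $H^s_\loc\times H^{-s}_\loc$.

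By mollification, $\langle\nu,\eta^2w\rangle\ge0$ if $w,\nu\ge0$, which justifies \eqref{eqn: sign}. By translating $w$ slightly, $\langle\nu,\eta w\rangle=0$ if $w$ and $\nu$ are supported on opposite closed sides of a smooth graph.

The distributions $\chi_\pm^\lambda$ and their $\lambda$-derivatives lie in $H^\sigma_\loc$ for $\sigma<\lambda+1/2$. For $\tau\ne0$, the Fourier transform of $\chi_\pm^\lambda$ is $(\pm i\tau)^{-\lambda-1}$. Hence, for integers $k$,
\begin{equation}\label{eqn: fourier}
|\tau|^{2s}\,\widehat{\chi_+^{s+k}}=(-1)^{k+1}\,\widehat{\chi_-^{k-s}}\qquad\text{for }\tau\ne0.
\end{equation}

Let $p(\xi)$ be positive, even, smooth, and homogeneous of degree $2s$ on $\R^n\setminus\{0\}$. A pair $Z=(w,\nu)$ on $\R^n$ is an \emph{entire pair of growth $\beta$} for $p$ if
\[
\|Z\|_R\le CR^\beta\quad\text{for }R\ge1\qquad\text{and}\qquad p\,\widehat w=\widehat\nu\quad\text{away from the origin.}
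\]
By \eqref{eqn: fourier}, half-space solutions are entire pairs. We use three \emph{models}:
\[
H^+:=(1,0),\qquad H^-:=(0,1),\qquad H:=H_{e_n}.
\]
Their degrees are $0$, $2s$, and $1+s$.

A family of solutions $(P,U)$ on a ball is \emph{bounded} if the following hold on compact subsets. The operators are bounded as classical pseudodifferential operators, $p\ge c|\xi|^{2s}$, the pairs $U$ are bounded in $H^s\times H^{-s}$, and the functions in \eqref{eqn: problem} are bounded in $C^\infty$. Changes of variables that are bounded in $C^\infty$, together with their inverses, preserve boundedness. After a fixed dilation, we always take the ball to be $B_{10}$. Constants are uniform over the bounded family under discussion.

Fix $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $Z=(w,\nu)$, put
\[
\bP Z:=P(\zeta w)-\nu\qquad\text{in }B_{1/4}.
\]

Finally, let $g(x')$ be a polynomial of bounded degree with coefficients of size at most $t\le1$, and let $u^g(x):=u(x',x_n+g(x'))$. Taylor's formula and interpolation give
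\begin{equation}\label{eqn: shear}
\|u^g-u\|_{H^\sigma}\le Ct\|u\|_{H^{\sigma+1}},\qquad
\|u^g-u-g\,\pa_nu\|_{H^\sigma}\le Ct^{5/4}\|u\|_{H^{\sigma+5/4}}.
\end{equation}
Here the norms on the left are over any fixed ball, and those on the right are over a larger one.

\subsection{Basic Compactness Results}

\begin{lemma}\label{lem: compact}
Let $P_j$ be a bounded sequence of operators, let $r_j\to0$, and let $K>\beta>0$ with $K$ an integer. Suppose that
\begin{equation}\label{eqn: growth}
\|Z_j\|_\rho\le C\vep_j(\rho/r_j)^\beta\qquad\text{for }r_j\le\rho\le1.
\end{equation}
Along a subsequence, $p_j(0,\cdot)\to p$ in $C^\infty(S^{n-1})$, and $(w_j,\nu_j):=\vep_j^{-1}(Z_j)_{r_j}$ converges weakly to some $Z=(w,\nu)$. Moreover:
\begin{enumerate}
\item[(i)] For $|\alpha|=K$, we have $\vep_j^{-1}\pa^\alpha(\bP_jZ_j)_{r_j}\to(\pa^\alpha p(D))w-\pa^\alpha\nu$ as distributions.
\item[(ii)] Suppose that
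\begin{equation}\label{eqn: remainder}
r_j^{2s+K}\|\nabla^K\bP_jZ_j\|_{L^\infty(B_{1/4})}=o(\vep_j).
\end{equation}
Then $Z$ is an entire pair of growth $\beta$. If also $\limsup\langle\nu_j,\eta^2w_j\rangle\le\langle\nu,\eta^2w\rangle$ for all $\eta\in C_c^\infty$, then the convergence is strong.
\item[(iii)] If $(P_j,Z_j)$ is a bounded sequence of solutions and $\vep_j\ge r_j^\beta$, then $(w_j,\nu_j)$ is a bounded sequence of solutions on every ball, for operators with principal symbols $p_j(r_jx,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $P_j\zeta$ to the scale $r_j$, so that its symbol near the origin becomes $r_j^{2s}\sigma_j(r_jx,\xi/r_j)$, with $\sigma_j$ the full symbol of $P_j$. Split the result as $Q_j+S_j$, where the kernel of $Q_j$ is obtained by multiplying by a fixed cutoff in $x-y$ that equals $1$ near $0$. Then
\begin{equation}\label{eqn: split}
h_j:=Q_jw_j-\nu_j=\vep_j^{-1}(\bP_jZ_j)_{r_j}-S_jw_j.
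\end{equation}
On each ball, the $Q_j$ are bounded classical operators, and $S_j$ has a smooth kernel with
\[
|\nabla_x^mS_j(x,y)|\le C_m(1+|x-y|)^{-n-2s-m}.
\]
Along a subsequence, $Q_j\to Q$ in the local symbol topology and $S_j\to S$ smoothly, where $Q+S=p(D)$. By \eqref{eqn: growth}, $\nabla^mS_jw_j$ is locally bounded for each $m\ge K$, and the contribution of $\{|y|>R\}$ to it is $O(R^{\beta-2s-m})$. This proves (i).

Under \eqref{eqn: remainder}, the limit in (i) vanishes for all $|\alpha|=K$, so $p\widehat w=\widehat\nu$ away from the origin. Also, $h_j$ is bounded in $H^{-s}_\loc$ and $\nabla^Kh_j$ is locally bounded, so $h_j$ is precompact in $H^{-s}_\loc$. Hence
\[
Q_j(w_j-w)-(\nu_j-\nu)\to0\qquad\text{in }H^{-s}_\loc.
\]
Test this with $\eta^2(w_j-w)$. Commutators and lower order terms tend to zero by Rellich's theorem, so G\aa rding's inequality gives
\[
c\|\eta(w_j-w)\|_{H^s}^2\le\langle\nu_j,\eta^2w_j\rangle-\langle\nu,\eta^2w\rangle+o(1).
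\]
Thus $w_j\to w$ strongly, and then so does $\nu_j\to\nu$. This proves (ii). In case (iii), \eqref{eqn: split} bounds $\nabla^mh_j$ for every $m\ge K$, so $h_j$ is bounded in $C^\infty$.
\end{proof}

We call $(P_j,U_j,r_j,N_j)$ a \emph{blow-up sequence} with exponent $\beta$ if $(P_j,U_j)$ is a bounded sequence of solutions, $r_j\to0$, $N_j\ge r_j^\beta$, and \eqref{eqn: growth} holds with $Z_j=U_j$ and $\vep_j=N_j$. Since $\langle\mu_j,\eta^2v_j\rangle=0$ and weak limits are nonnegative, Lemma~\ref{lem: compact}(ii) applies. So a subsequence of $(U_j)_{r_j}/N_j$ converges strongly to an admissible entire pair of growth $\beta$.

Suppose that a solution $U$ does not satisfy $\|U\|_r=O(r^\beta)$. Choose $r_j$ to maximize $\rho^{-\beta}\|U\|_\rho$ over $[1/j,1]$ up to a factor of $2$. Then $r_j\to0$, and $N_j:=\|U\|_{r_j}$ satisfies
\begin{equation}\label{eqn: good scales}
N_jr_j^{-\beta}\to\infty\qquad\text{and}\qquad\|U\|_\rho\le2N_j(\rho/r_j)^\beta\quad\text{for }r_j\le\rho\le1.
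\end{equation}
By strong convergence, the resulting blow-up is nonzero.

\section{The Linearized Problem}\label{sec: linear}

\begin{definition}
An entire pair $(w,\nu)$ is a \emph{Jacobi field} of $H$ if $w$ is supported in $\{x_n\ge0\}$ and $\nu$ is supported in $\{x_n\le0\}$. It is a Jacobi field of $H^+$ if $\nu=0$, and of $H^-$ if $w=0$.
\end{definition}

The nonzero component of a Jacobi field of $H^\pm$ is a polynomial, since its Fourier transform is supported at the origin. For $H$, we have the following Liouville theorem, whose proof we defer to Section~\ref{sec: liouville}.

\begin{proposition}\label{prop: liouville}
Every Jacobi field of $H$ is a finite sum
\[
J=\sum_{k\ge0}\big(A_k(x')\chi_+^{s+k}(x_n),\ B_k(x')\chi_-^{k-s}(x_n)\big),
\]
where $A_k,B_k$ are polynomials and $B_0=-p(e_n)A_0$. The $A_k$ may be chosen freely, and they determine the $B_k$ linearly and continuously in $p$. The homogeneous parts of $J$ are Jacobi fields, with degrees in $\{s,s+1,\dots\}$.
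\end{proposition}

In particular, the term with $k=0$ equals $A_0\,\pa_nH$.

\begin{proposition}[Linearization]\label{prop: linearize}
Let $\sH$ be a model, and let $(P_j,U_j)$ be a bounded sequence of solutions. Let $r_j\to0$ and $\vep_j=o(N_j)$. Suppose that the pairs $Y_j$ and $A_j$ have the following properties.
\begin{enumerate}
\item[(a)] $Z_j:=U_j-Y_j$ satisfies \eqref{eqn: growth} and \eqref{eqn: remainder}.
\item[(b)] For each $R$, the pair $A_j$ is admissible in $B_{Rr_j}$ for large $j$, and $\|A_j-Y_j\|_{Rr_j}=o(\vep_j)$.
\item[(c)] On each compact set on which $\sH$ is smooth, $(A_j)_{r_j}/N_j$ is continuous for large $j$ and converges uniformly to $\sH$.
\end{enumerate}
Then a subsequence of $\vep_j^{-1}(Z_j)_{r_j}$ converges strongly to a Jacobi field of $\sH$ of growth $\beta$.
\end{proposition}

\begin{proof}
Let $(w,\nu)$ be the weak limit given by Lemma~\ref{lem: compact}. Write $(U_j)_{r_j}=(v_j,\mu_j)$ and $(A_j)_{r_j}=(V_j,M_j)$. By (b), the pair $\vep_j^{-1}(v_j-V_j,\mu_j-M_j)$ differs from $\vep_j^{-1}(Z_j)_{r_j}$ by a term that tends to zero strongly. In particular, it is bounded, and \eqref{eqn: sign} gives
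\[
0\le\langle\mu_j,\eta^2V_j\rangle+\langle M_j,\eta^2v_j\rangle\le C_\eta\,\vep_j^2.
\]
Let $\eta$ be supported in the open set where the second component of $\sH$ is smooth and positive. On the support of $\eta$, we have $M_j\ge cN_j$ and $V_j=0$. Hence $\int\eta^2v_j/\vep_j\le C\vep_j/N_j\to0$, and $w=0$ on that set. In the same way, $\nu=0$ where the first component of $\sH$ is positive.

So $(w,\nu)$ is a Jacobi field, and $\langle\nu,\eta^2w\rangle=0$ for every $\eta$. By \eqref{eqn: sign}, the last hypothesis of Lemma~\ref{lem: compact}(ii) holds, and the convergence is strong.
\end{proof}

\section{Approximate Solutions along a Hyperplane}\label{sec: approx}

An \emph{edge pair} is a finite sum of terms
\[
\Big(a(x')\,\pa_\lambda^l\chi_+^\lambda\big|_{\lambda=s+k}(x_n),\ \ b(x')\,\pa_\lambda^l\chi_-^\lambda\big|_{\lambda=k-s}(x_n)\Big),\qquad k,l\ge0,
\]
with smooth real coefficients. We call $k$ the \emph{index} of the term, and we call the term \emph{logarithmic} if $l>0$. An edge pair $Y$ has \emph{weight at least $d$} if each coefficient of index $k$ vanishes at $x'=0$ to order at least $d-s-k$. In that case,
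\begin{equation}\label{eqn: weight}
\|Y\|_r\le Cr^d|\log r|^C\qquad\text{for }r\le1/2.
\end{equation}
Weights take values in $s+\Z$, so the logarithm can be dropped when $d\notin s+\Z$.

Edge pairs are conormal to $\{x_n=0\}$. By the symbol calculus for conormal distributions \cite[Section 18.2]{H}, for every $K$,
\begin{equation}\label{eqn: conormal}
\bP Y=\sum_{k\le K+3}\int_{|\tau|>1}e^{ix_n\tau}|\tau|^{s-1-k}\,g_k^{\operatorname{sgn}\tau}(x',\log|\tau|)\,d\tau\qquad\text{modulo }C^K(B_{1/4}).
\end{equation}
Here the $g_k^\pm$ are polynomials in $\log|\tau|$ whose coefficients are smooth in $x'$. To obtain \eqref{eqn: conormal}, one applies $P$ to $a(x')e^{ix_n\tau}$, expands the symbol about $\xi=(0,\tau)$ and $x_n=0$, and trades powers of $x_n$ for derivatives in $\tau$. The terms of $Y$ with index $k$ contribute only to $g_{k'}^\pm$ with $k'\ge k$. Their contribution to $g^\pm_k$ is found by replacing $P$ with the one-dimensional multiplier $p(x',0;e_n)|\tau|^{2s}$. All bounds are uniform in bounded families.

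We say that $\bP Y$ has \emph{weight at least $d$} if the coefficients of each $g_k^\pm$ vanish at $x'=0$ to order at least $d-s-k$.

\begin{lemma}\label{lem: weight}
\emph{(i)} If $U$ is a solution, $Y$ is an edge pair, and $\|U-Y\|_r=O(r^\beta)$ with $\beta>0$, then $\bP Y$ has weight at least $\beta$.

\emph{(ii)} If $J$ is a Jacobi field of $H$ for $p(0,\cdot)$ that is homogeneous of degree $d$, then $\bP J$ has weight at least $d+1$.
\end{lemma}

\begin{proof}
Suppose that $\bP Y$ has exact weight $m$, and take $K>m$. Let $l$ be the highest power of the logarithm among the Taylor terms of weight $m$ in \eqref{eqn: conormal}. Rescaling \eqref{eqn: conormal} shows that, as $r\to0$,
\[
r^{-m}|\log r|^{-l}\,\pa_n^K(\bP Y)_r\ \longrightarrow\sum_{|\alpha|+k+s=m}(x')^\alpha\int e^{ix_n\tau}\tau^K|\tau|^{s-1-k}c_\alpha^{\operatorname{sgn}\tau}\,d\tau
\]
as distributions, where not all $c_\alpha^\pm$ vanish. This limit is nonzero.

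In case (i), take $K>\beta$ and apply Lemma~\ref{lem: compact}(i) to $U-Y$. Since $\bP U$ is smooth, $r^{-\beta}\pa_n^K(\bP Y)_r$ is bounded as a distribution. Hence $m\ge\beta$.

In case (ii), write $J=(w,\nu)$ and take $K>d$. By the same lemma, $r^{-d}\pa_n^K(\bP J)_r$ tends to $(\pa_n^Kp(D))w-\pa_n^K\nu$. This limit is a polynomial, and it is homogeneous of negative degree, so it vanishes. Hence $m>d$.
\end{proof}

Taking $U=0$ in (i) and using \eqref{eqn: weight}, we see that $\bP Y$ has weight at least $d$ whenever $Y$ does.

A \emph{profile} is an edge pair with no terms of index $0$ and no logarithmic terms of index $1$, whose term $(a_1\chi_+^{1+s},b_1\chi_-^{1-s})$ of index $1$ has $a_1(0)>0$.

\begin{lemma}\label{lem: correct}
Let $Y$ be an edge pair such that $\bP Y$ has weight at least $d$, and let $K>d$. There is an edge pair $Y'$ of weight at least $d$ such that $\bP(Y+Y')\in C^K(B_{1/4})$, with uniform bounds in bounded families. If $Y$ is a profile, then $Y+Y'$ is a profile with the same $a_1$ and with $b_1=p(x',0;e_n)\,a_1$.
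\end{lemma}

\begin{proof}
We remove $g_0^\pm,g_1^\pm,\dots$ in turn. The Fourier transforms in $x_n$ of the terms of index $k$ are the pairs
\[
\big((i\tau)^{-s-k-1}A(\log(i\tau)),\ (-i\tau)^{s-k-1}B(\log(-i\tau))\big),
\]
where $A$ and $B$ are polynomials with coefficients depending on $x'$. Put $L=\log|\tau|$, and absorb the factor $(-1)^{k+1}p(x',0;e_n)$ into $A$. By \eqref{eqn: fourier}, cancelling $g_k^\pm$ amounts to solving
\[
A(L\pm i\pi/2)-B(L\mp i\pi/2)=G^\pm(L),
\]
where $G^\pm$ are constant multiples of $g_k^\pm$. Eliminating $B$ gives
\[
A(L+i\pi)-A(L-i\pi)=G^+(L+i\pi/2)-G^-(L-i\pi/2).
\]
This equation has a unique polynomial solution with $A(0)=0$, and $B$ is then determined.

The coefficients of $A$ and $B$ vanish at $x'=0$ to at least the same order as those of $g_k^\pm$. So the new term has weight at least $d$, and so do the errors it creates, all of which have higher index. After finitely many steps, the remainder is of class $C^K$. We then take real parts, which is allowed because $P$ is real.

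For a profile, $g_0^\pm=0$, and $g_1^\pm$ is removed by replacing $b_1$ with $p(x',0;e_n)a_1$.
\end{proof}

Apply Lemmas~\ref{lem: weight}(ii) and \ref{lem: correct} to a basis of homogeneous Jacobi fields of $H$ of degree less than $K-1$. We obtain a linear map $J\mapsto J^\sharp$ such that $\bP J^\sharp\in C^K$ and such that $J^\sharp-J$ has weight at least $d+1$ when $J$ has degree $d$. In particular,
\begin{equation}\label{eqn: sharp}
\|J^\sharp-J\|_r\le Cr^{1/2}\|J\|_r\qquad\text{for }r\le1.
\end{equation}
Note that $H$ is itself a Jacobi field. We put $(H^\pm)^\sharp:=H^\pm$, for which $\bP H^\pm$ is already smooth.

\section{The Low Regularity Case}\label{sec: low}

Fix a bounded family of solutions, a model $\sH$ of degree $d$, and an exponent $\beta\in(d,d+1)$. Put $\beta':=(d+\beta)/2$. For $|X|\le1$ and $b\in\R^{n-1}$ with $|b|\le1$, let $H^\pm_{X,b}:=H^\pm$ and
\[
H_{X,b}:=\big(\chi_+^{1+s}(\ell),\ p(X,\nabla\ell)\,\chi_-^{1-s}(\ell)\big),\qquad\ell(x):=x_n-X_n-b\cdot(x'-X').
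\]
For $a>0$ and $0<r\le1$, define the \emph{excess}
\[
\cE(X,b,a,r):=(1+a)r^\beta+\sup_{r\le\rho\le1}(r/\rho)^\beta\,\|U-a\sH_{X,b}\|_{X,\rho}.
\]

\begin{proposition}\label{prop: eps}
There are $\delta,C>0$ with the following property. Suppose that $|X|\le1/2$ and
\[
\omega:=\frac{\cE(X,0,a,r)}{ar^d}\le\delta.
\]
Then there are $X_*=X+ce_n$, $b_*$, and $a_*$ with $|c|/r+|b_*|+|a_*/a-1|\le C\omega\le1/2$ such that
\begin{equation}\label{eqn: first expansion}
\|U-a_*\sH_{X_*,b_*}\|_{X_*,\rho}\le C\omega\,ar^d\max\big\{(\rho/r)^{\beta'},(\rho/r)^\beta\big\}\qquad\text{for }0<\rho\le1.
\end{equation}
If $\sH=H^\pm$, then $c=0$ and $b_*=0$.
\end{proposition}

\begin{proof}
By \eqref{eqn: shear}, if $\tilde X-X$ is vertical and the bracket below is at most $1$, then
\begin{equation}\label{eqn: lipschitz}
\|a\sH_{X,b}-\tilde a\sH_{\tilde X,\tilde b}\|_{X,\rho}\le Ca\rho^d\Big[\frac{|\tilde X-X|}{\rho}+|\tilde b-b|+\Big|\frac{\tilde a}a-1\Big|\Big].
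\end{equation}

\smallskip\noindent\emph{Step 1: There are $\theta,\delta_0\in(0,1)$ and $C$ such that the following holds. If $|X|,|b|\le3/4$ and $\vep:=\cE(X,b,a,r)\le\delta_0ar^d$, then there are $\tilde X,\tilde b,\tilde a$ for which the bracket in \eqref{eqn: lipschitz} at $\rho=r$ is at most $C\vep/(ar^d)$ and}
\[
\cE(\tilde X,\tilde b,\tilde a,\theta r)\le\theta^{\beta'}\vep.
\]

We fix $\theta$ below. Suppose the claim fails along a sequence with $\vep_j=o(a_jr_j^d)$. Since $\vep_j\ge a_jr_j^\beta$, we have $r_j\to0$. Work in the coordinates $(x'-X_j',\ell_j(x))$, which change our norms by bounded factors. Apply Proposition~\ref{prop: linearize} with
\[
A_j=a_j\sH,\qquad Y_j=a_j\sH^\sharp,\qquad N_j=a_jr_j^d,\qquad K>\beta+2.
\]
Its hypotheses hold because $\vep_j\ge(1+a_j)r_j^\beta$ and $\|\sH^\sharp-\sH\|_\rho\le C\rho^{d+1}|\log\rho|^C$ for small $\rho$. So $\vep_j^{-1}(U_j-a_j\sH)_{r_j}$ converges strongly to a Jacobi field $J$ of growth $\beta$, and $J$ is bounded independently of $\theta$.

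If $\sH=H^\pm$, then $J$ is a multiple of $\sH$. If $\sH=H$, then by Proposition~\ref{prop: liouville}, $J$ is determined by its first component, which lies in the span of $\chi_+^s$, $x_i\chi_+^s$ for $i<n$, and $\chi_+^{1+s}$. The half-space solutions of the frozen operator form a $C^1$ family of entire pairs, parametrized by height, slope, and amplitude. The derivatives of this family at $H$ are Jacobi fields whose first components span the same space.

Thus, in every case, we can change the parameters by $O(\vep_j/N_j)$ so as to absorb $\vep_jJ$, up to an error $o(\vep_j)$ at the scale $r_j$. Moving the point at which $p$ is frozen adds an error $O(r_j\vep_j)$. With the new parameters,
\[
\|U_j-\tilde a_j\sH_{\tilde X_j,\tilde b_j}\|_{\tilde X_j,\rho}\le
\begin{cases}
o(\vep_j)&\text{if }\theta r_j\le\rho\le r_j,\\
C\vep_j(\rho/r_j)^\beta&\text{if }r_j\le\rho\le1.
\end{cases}
\]
The second line follows from \eqref{eqn: lipschitz} if $\rho\le1/2$, and from the trivial bound $C(1+a_j)$ if $\rho\ge1/2$. So the new excess at radius $\theta r_j$ is at most $(C_1\theta^\beta+o(1))\vep_j$, with $C_1$ independent of $\theta$. This is a contradiction once $C_1\theta^\beta<\theta^{\beta'}$.

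\smallskip\noindent\emph{Step 2: Iteration.}

If $\delta$ is small, we may iterate Step~1 at the radii $r_k=\theta^kr$. The excess at the $k$th step is at most $\theta^{k\beta'}\omega ar^d$. The bracket at that step is at most $C\theta^{k(\beta'-d)}\omega$, which is summable. So the parameters stay in the allowed range and converge. Estimate \eqref{eqn: first expansion} follows from the excess bounds and \eqref{eqn: lipschitz}.
\end{proof}

The models $H^\pm$ yield the following replacement for nondegeneracy arguments by barriers.

\begin{corollary}\label{cor: interior}
Let $U_j=(v_j,\mu_j)$ be a bounded sequence of solutions that converges strongly, near a point $x_0$, to $(V,0)$ with $V$ smooth and positive. Then, in a fixed neighborhood of $x_0$ and for large $j$, we have $\mu_j=0$ and $V/2\le v_j\le2V$. If instead the limit is $(0,M)$ with $M$ smooth and positive, then $v_j=0$ and $M/2\le\mu_j\le2M$ there.
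\end{corollary}

\begin{proof}
Translate $x_0$ to the origin and dilate. In the first case, take $\sH=H^+$, $\beta=1/2$, and $a=V(X)$. Then $\cE(X,0,a,r)\le Cr^{1/2}+o(1)$ as $j\to\infty$, uniformly for $X$ near $0$. So Proposition~\ref{prop: eps} applies for a fixed small $r$ and all large $j$. By \eqref{eqn: first expansion}, $v_j$ has Lebesgue value $a_*\in[a/2,2a]$ at each such $X$. As $v_j$ is bounded below by a positive constant, admissibility gives $\mu_j=0$.

In the second case, take $\sH=H^-$, $\beta=2s+1/2$, and $a=M(X)$. Now \eqref{eqn: first expansion} shows that $v_j$ has Lebesgue value $0$ at each such $X$. So $v_j=0$, the function $\mu_j$ is smooth, and $\mu_j(X)=a_*$.
\end{proof}

\begin{proposition}\label{prop: graph}
Let $(P_j,U_j,r_j,N_j)$ be a blow-up sequence, with exponent less than $2+s$, that converges to $H$. For large $j$, there is a Lipschitz function $\gamma$ on $B'_{r_j}$, with $|\gamma|\le r_j/10$, such that the following holds in $B'_{r_j}\times(-r_j/2,r_j/2)$. Writing $t=x_n-\gamma(x')$,
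\begin{equation}\label{eqn: two sides}
\mu_j=0,\ \ v_j\asymp t^{1+s}\quad\text{for }t>0;\qquad v_j=0,\ \ \mu_j\asymp|t|^{1-s}\quad\text{for }t<0.
\end{equation}
Moreover, there is $\beta'\in(1+s,2+s)$ such that, at each point $X$ of the graph of $\gamma$,
\begin{equation}\label{eqn: start}
\|U_j-a_XH_{X,b_X}\|_{X,\rho}\le C\rho^{\beta'}\qquad\text{for }\rho\le1,
\end{equation}
with $|b_X|\le1$ and $1/C\le a_X\le C$. The constants may depend on $j$ but not on $X$.
\end{proposition}

\begin{proof}
Choose $\beta\in(1+s,2+s)$ larger than the exponent of the sequence, and let $a_j=N_jr_j^{-1-s}$. By strong convergence and the growth bound,
\[
\omega_j:=\sup_{|x'|<r_j}\cE((x',0),0,a_j,r_j)/N_j\to0.
\]
Apply Proposition~\ref{prop: eps} at each point $(x',0)$, and define $\gamma(x')$ by $X_*=(x',\gamma(x'))$. Then $|\gamma|\le C\omega_jr_j$, and \eqref{eqn: start} follows from \eqref{eqn: first expansion}.

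Now take any points $X_j$ on these graphs and any radii $\rho_j\le r_j$. By \eqref{eqn: first expansion}, the pairs $(U_j)_{X_j,\rho_j}/(a_j\rho_j^{1+s})$ converge strongly to $H$. By \eqref{eqn: first expansion} and Lemma~\ref{lem: compact}(iii), they form a bounded sequence of solutions. Apply Corollary~\ref{cor: interior} at the points $\pm e_n$.

Since $X_j$ and $\rho_j$ were arbitrary, there is $c>0$ such that the following holds for all large $j$, all $X$ on the graph, and all $\rho\le r_j$. In $B_{c\rho}(X+\rho e_n)$, we have $\mu_j=0$ and $v_j\asymp a_j\rho^{1+s}$. In $B_{c\rho}(X-\rho e_n)$, we have $v_j=0$ and $\mu_j\asymp a_j\rho^{1-s}$. This gives \eqref{eqn: two sides}. These balls contain no point of the graph, so $\gamma$ is Lipschitz.
\end{proof}

\section{Higher Order Expansions}\label{sec: high}

A bounded family of solutions is \emph{approximable to order $\beta$} if each of its members $U$ has a profile $Y$ such that
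\[
\|U-Y\|_r\le Cr^\beta\qquad\text{for }r\le1.
\]
We require that the profiles have boundedly many terms, of bounded index and logarithmic order, with coefficients bounded in $C^\infty$ and with $a_1(0)\ge1/C$.

\begin{proposition}\label{prop: bootstrap}
Let $\beta,\beta_1\notin s+\Z$ satisfy
\[
1+s<\beta<\beta_1\le\beta+\min\{1/4,\,(\beta-1-s)/8\}.
\]
A bounded family that is approximable to order $\beta$ becomes approximable to order $\beta_1$ after changes of variables $x\mapsto(x',x_n+g(x'))$. Here $g$ is a polynomial that depends on the member of the family, has bounded degree and coefficients, and vanishes at $0$.
\end{proposition}

\begin{proof}
Fix $K>\beta_1+2$. By Lemmas~\ref{lem: weight}(i) and \ref{lem: correct}, we may assume that $\bP Y$ is bounded in $C^K$ and that $b_1=p(x',0;e_n)a_1$. Put $a=a_1(0)$ and $Z=U-Y$. Let $\mathcal J$ be the finite-dimensional space of Jacobi fields of $H$ of degree less than $\beta_1$.

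\smallskip\noindent\emph{Step 1: Bending the edge.}

By Proposition~\ref{prop: liouville}, each $J\in\mathcal J$ can be written as $J=ag(x')\,\pa_nH+J'$, where $g$ is a polynomial and $J'$ has no term of index $0$. Define
\[
A^J(x):=(Y+J')(x',x_n+g(x')).
\]
Suppose that $\|J\|_r\le tr^{1+s}$. We claim that, for each $R$ and for $r$ and $t$ small, $A^J$ is admissible in $B_{Rr}$ and
\begin{equation}\label{eqn: bend}
\|A^J-Y-J\|_{Rr}\le C_R\,r^{1+s}\big(t^{5/4}+tr^{1/2}\big).
\end{equation}

Indeed, $r^{-1-s}(Y+J')_r=aH+E$, where $E$ has size $O(r^{1/2}+t)$ in two senses. It has this size in $H^{s+1}_\loc\times H^{1-s}_\loc$. Also, its components are locally bounded by $C(r^{1/2}+t)$ times $(x_n)_+^{1+s}$ and $(x_n)_-^{1-s}$ respectively. The second bound gives admissibility. It also shows that $A^J_r/(ar^{1+s})-H\to0$ locally uniformly off $\{x_n=0\}$ as $r,t\to0$. The polynomial $g(rx')/r$ has coefficients $O(t)$, and $H\in H^{s+5/4}_\loc\times H^{5/4-s}_\loc$. So \eqref{eqn: bend} follows by applying the second estimate in \eqref{eqn: shear} to $H$ and the first to $E$.

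We will use \eqref{eqn: bend} with $t\le Cr^{\beta-1-s}$. By the choice of $\beta_1$, its right-hand side is then $o(r^{\beta_1})$.

\smallskip\noindent\emph{Step 2: There is a bounded $J\in\mathcal J$ such that $\|Z-J\|_r\le Cr^{\beta_1}$ for $r\le1$.}

By \eqref{eqn: sharp}, $\|J^\sharp\|_r\asymp\|J\|_r$ for all $r$ below some fixed $r_0$. For such $r$, let $J^{(r)}\in\mathcal J$ minimize $\|Z-J^\sharp\|_r$, and call the minimum $D(r)$. Then
\[
D(r)\le Cr^\beta\qquad\text{and}\qquad\|J^{(r)}\|_r\le Cr^\beta.
\]
Let $\Theta(r)$ be the supremum of $\rho^{-\beta_1}D(\rho)$ over $\rho\in[r,r_0]$ and over the family. We claim that $\Theta$ is bounded.

If not, choose members of the family and radii $r_j\to0$ such that
\[
2D(r_j)\ge\vep_j:=\Theta(r_j)r_j^{\beta_1}\qquad\text{and}\qquad\Theta(r_j)\to\infty.
\]
For $r_j\le\rho\le\rho'\le\min\{2\rho,r_0\}$, we have $\|J^{(\rho)}-J^{(\rho')}\|_\rho\le C\Theta(r_j)\rho^{\beta_1}$. All degrees in $\mathcal J$ are less than $\beta_1$, so we can sum these bounds over dyadic scales, one degree at a time. We find that the coefficients of $J_j:=J^{(r_j)}$ are $O(\Theta(r_j))$ and that
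\[
\|Z-J_j^\sharp\|_\rho\le C\Theta(r_j)\rho^{\beta_1}\qquad\text{for }r_j\le\rho\le1.
\]
Thus $Y_j:=Y+J_j^\sharp$ satisfies hypothesis (a) of Proposition~\ref{prop: linearize} with exponent $\beta_1$. By Step~1 and \eqref{eqn: sharp}, hypotheses (b) and (c) hold with $A_j=A^{J_j}$ and $N_j=ar_j^{1+s}$. Also, $\vep_j\le Cr_j^\beta=o(N_j)$.

So $\vep_j^{-1}(Z-J_j^\sharp)_{r_j}$ converges strongly to a Jacobi field of degree less than $\beta_1$ for the limiting symbol. Take the Jacobi field for $p_j(0,\cdot)$ with the same first component, scale it back, and add it to $J_j$. This shows that $D(r_j)=o(\vep_j)$, a contradiction.

As $\Theta$ is bounded, the same dyadic sums show that $J^{(r)}$ converges to a bounded $J$ as $r\to0$, and that $\|Z-J^\sharp\|_r\le Cr^{\beta_1}$. Since $\|Z\|_r\le Cr^\beta$, the field $J$ has no part of degree less than $\beta$. By \eqref{eqn: sharp}, we may then replace $J^\sharp$ with $J$.

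\smallskip\noindent\emph{Step 3: Conclusion.}

Either $J=0$, or $J$ is homogeneous of degree $s+k\in(\beta,\beta_1)$ with $k\ge2$. By Steps~1 and 2,
\[
\|U-A^J\|_r\le Cr^{\beta_1}\qquad\text{for small }r.
\]
In the coordinates $(x',x_n+g(x'))$, the pair $A^J$ is $Y+J'$. This is a profile, and its value of $a_1(0)$ is still $a$.
\end{proof}

\section{Proof of Proposition~\ref{prop: liouville}}\label{sec: liouville}

Let $(w,\nu)$ be a Jacobi field of $H$.

\smallskip\noindent\emph{Step 1: $w$ and $\nu$ are polynomials in $x'$.}

Let $\phi\in C_c^\infty(\R^{n-1}\setminus\{0\})$ be real and even, and put $w^\phi=\phi(D')w$ and $\nu^\phi=\phi(D')\nu$. These are supported in the same half-spaces as $w$ and $\nu$, and their local norms grow at most polynomially. Modify $p$ in a small ball about the origin to obtain a smooth even symbol $\tilde p\ge c\langle\xi\rangle^{2s}$ that agrees with $p$ on $\operatorname{supp}\phi\times\R$. Then $\tilde p(D)w^\phi=\nu^\phi$.

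Let $\psi=\langle\delta x\rangle^{-m}$, with $m$ so large that $\psi w^\phi\in H^s$ and $\psi\nu^\phi\in H^{-s}$. Each derivative of $\psi$ is $O(\delta\psi)$. Hence $\psi\tilde p(D)\psi^{-1}-\tilde p(D)$ has norm $O(\delta)$ from $H^s$ to $H^{-s}$. By the support conditions,
\[
0=\langle\psi\nu^\phi,\psi w^\phi\rangle=\langle\psi\,\tilde p(D)w^\phi,\psi w^\phi\rangle\ge(c-C\delta)\|\psi w^\phi\|_{H^s}^2.
\]
Taking $\delta$ small gives $w^\phi=0$, and hence $\nu^\phi=0$. So $\widehat w$ and $\widehat\nu$ are supported in $\{\xi'=0\}$. Tempered distributions have finite order, and Step~1 follows.

\smallskip\noindent\emph{Step 2: The one-dimensional case.}

Suppose that $w(t)\in H^s_\loc(\R)$ and $\nu(t)$ are tempered, that they are supported in $t\ge0$ and $t\le0$ respectively, and that $|\tau|^{2s}\widehat w=\widehat\nu$ for $\tau\ne0$. Put
\[
z_+:=\chi_+^{-s-1}*w\qquad\text{and}\qquad z_-:=\chi_-^{s-1}*\nu.
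\]
These are supported in $t\ge0$ and $t\le0$ respectively. For $\tau\ne0$,
\[
\widehat{z}_+=(i\tau)^s\widehat w=(-i\tau)^{-s}\widehat\nu=\widehat{z}_-.
\]
So $z_+-z_-$ is a polynomial $q$. As $z_+\in L^2_\loc$, it follows that $z_+=q\mathbf 1_{t>0}$ and $z_-=-q\mathbf 1_{t<0}$. Inverting the convolutions shows that $(w,\nu)$ is a finite linear combination of the pairs
\[
\big(\chi_+^{s+k},(-1)^{k+1}\chi_-^{k-s}\big),\qquad k\ge0.
\]

\smallskip\noindent\emph{Step 3: Conclusion.}

Since $p$ is even and homogeneous,
\[
\pa_{\xi'}^\alpha p(0,\tau)=c_\alpha|\tau|^{2s}\tau^{-|\alpha|},\qquad c_\alpha:=\pa^\alpha_{\xi'}p(e_n).
\]
Let $I$ denote integration in $x_n$ from $-\infty$. If $w$ is a polynomial in $x'$ supported in $\{x_n\ge0\}$, then away from the origin
\[
p\,\widehat w=|\xi_n|^{2s}\,\widehat{Tw},\qquad Tw:=\sum_\alpha\frac{c_\alpha}{\alpha!}\,\pa_{x'}^\alpha I^{|\alpha|}w.
\]
Thus $(w,\nu)$ is a Jacobi field exactly when the coefficient of each monomial in $x'$ in $(Tw,\nu)$ is as in Step~2.

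The operator $T$ is $p(e_n)$ times the identity plus an operator that lowers the degree in $x'$. So it is invertible, and its inverse has the same form. Both $T$ and $T^{-1}$ preserve the span of the functions $(x')^\alpha\chi_+^{s+k}$, and both preserve homogeneity. Also, $T$ multiplies the term of index $0$ by $p(e_n)$. All the assertions follow. \qed

\section{Proofs of the Main Results}\label{sec: proofs}

Throughout, $x_0=0$.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
After a rotation, Proposition~\ref{prop: graph} applies with $U_j=U$. Fix a large $j$. Near the origin, $\Gamma$ is the graph of a Lipschitz function $\gamma$, and \eqref{eqn: two sides} holds. By \eqref{eqn: start}, every point of this graph is regular. The origin lies on the graph, since otherwise one component of each blow-up would vanish.

It remains to show that $\gamma$ is smooth. For $X$ on the graph, use the coordinates
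\[
\big(x'-X',\ x_n-X_n-b_X\cdot(x'-X')\big).
\]
This gives a bounded family of solutions indexed by $X$. By \eqref{eqn: start}, it is approximable to order $\beta'>1+s$, with profiles $a_XH$. The gain allowed in Proposition~\ref{prop: bootstrap} does not decrease as $\beta$ increases, so finitely many applications reach any prescribed order $\beta$.

Hence there are polynomials $q_X$, with bounded degree and coefficients and with $q_X(X')=X_n$, and there are functions $V_X$, such that
\[
\int_{B_\rho(X)}|v-V_X|^2\,dx\le C\rho^{n+2\beta}\qquad\text{and}\qquad V_X\asymp(x_n-q_X(x'))_+^{1+s}\ \text{ near }X.
\]
All constants are independent of $X$. Between the graphs of $\gamma$ and $q_X$, one of $v$ and $V_X$ vanishes. The other is at least $c$ times the $(1+s)$th power of the height above the lower graph. Both graphs are Lipschitz and pass through $X$. Integrating over the region between them gives, for small $\rho$,
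\[
\rho^{1-n}\int_{B'_\rho(X')}|\gamma-q_X|^{3+2s}\,dx'\le C\rho^{2\beta+1}.
\]
So, uniformly in $X$, the function $\gamma$ is approximated in mean by polynomials to order $(2\beta+1)/(3+2s)$. As $\beta$ is arbitrary, Campanato's theorem \cite{C} shows that $\gamma\in C^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: flat}]
Suppose that $\|U\|_r=O(r^\beta)$ fails for some $\beta<2+s$. By \eqref{eqn: good scales}, there is a nonzero admissible blow-up $(v_\infty,\mu_\infty)$ of growth $\beta$. By flatness, after a rotation, it is a Jacobi field of $H$. Proposition~\ref{prop: liouville} gives
\[
v_\infty=(c+m\cdot x')\chi_+^s+\lambda\chi_+^{1+s}.
\]
Since $v_\infty\ge0$, we have $m=0$ and $c\ge0$. Then
\[
\mu_\infty=p(0,e_n)\big(-c\chi_-^{-s}+\lambda\chi_-^{1-s}\big).
\]
If $c>0$, this is not a nonnegative measure. It is negative near $x_n=0$ if $s<1$, it has a negative Dirac part if $s=1$, and it is not locally finite if $s>1$. So $c=0$ and $\lambda>0$, and the origin is regular.
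\end{proof}

For Theorem~\ref{thm: dichotomy}, we use the following facts about the thin obstacle problem with zero obstacle and weight $|y|^{1-2s}$; see \cite{CSS,FoSp}. At a free boundary point, Almgren's frequency is nondecreasing and at least $1+s$. Solutions with bounded frequency are strongly compact in the weighted $H^1_\loc$ after normalization. A homogeneous solution that has a free boundary point at the origin and degree less than $2$ is a multiple of the extension of $(x\cdot e)_+^{1+s}$.

\begin{lemma}\label{lem: blowdown}
Let $s\in(0,1)$ and $\beta\in(1+s,2)$, with $\beta\ne1+2s$. Let $U=(v,\mu)$ be a nonzero admissible entire pair of growth $\beta$ for $|\xi|^{2s}$. Then there are $R_m\to\infty$ and $N_m>0$ such that $U_{R_m}/N_m$ converges strongly to a rotation of a model, and
\[
\|U\|_\rho\le CN_m(\rho/R_m)^\beta\qquad\text{for }\rho\ge R_m.
\]
\end{lemma}

\begin{proof}
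If one component of $U$ vanishes, the other is a nonnegative polynomial of degree less than $2$. It is then constant, and we are done. So assume that neither component vanishes.

We first extend $v$ to $\{y>0\}\subset\R^{n+1}$. Write $v=\sum_{k\ge0}v_k$ by a smooth dyadic partition of unity, and let $\tilde v_k$ be the extension \cite{CS} of $v_k$. For $k\ge1$, we have $\tilde v_k=y^{2s}G_k$ in the ball of radius $c2^k$, where $G_k$ is smooth, even in $y$, and satisfies
\[
|\nabla^lG_k|\le C_l\,2^{k(\beta-2s-l)}.
\]
Let $\ell_k(x)$ be the Taylor polynomial of $G_k$ at the origin of degree less than $\beta-2s$, which is affine. Put $\ell_0=0$. Then
\[
\tilde v:=\sum_k\big(\tilde v_k-y^{2s}\ell_k\big)
\]
converges, solves the extension equation, has trace $v$, and grows at most like $R^\beta$ in weighted $L^2$ mean. Its normalized conormal derivative has Fourier transform $|\xi|^{2s}\widehat v$ away from the origin. So it differs from $\mu$ by a polynomial of degree less than $\beta-2s$. Adding a multiple of $y^{2s}$ times that polynomial to $\tilde v$, we obtain a global solution of the thin obstacle problem with data $(v,\mu)$.

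Since neither $v$ nor $\mu$ vanishes, this solution has a free boundary point. The frequency at that point increases to some $\kappa\in[1+s,\beta]$. So a sequence of blow-downs converges strongly to a nonzero solution that is homogeneous of degree $\kappa$. The frequency bound gives the stated growth estimate.

The limit cannot vanish identically on $\{y=0\}$. If it did, it would be $y^{2s}$ times a linear function of $x$, which violates the sign of the conormal derivative. So the origin is a free boundary point of the limit, and the limit is a half-space solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: dichotomy}]
Increasing $\beta$ slightly, we may assume that $\beta\ne1+2s$. If the theorem fails, there are solutions $(P_j,U_j)$ with $p_j(0,\cdot)\to|\xi|^{2s}$ in $C^\infty(S^{n-1})$, for each of which the origin lies in $\Gamma$, is not regular, and does not satisfy $\|U_j\|_r=O(r^\beta)$.

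We first make this sequence bounded. For each $j$, take a radius $r$ and a number $N$ as in \eqref{eqn: good scales}, and replace $U_j$ by $(U_j)_{jr}/(j^\beta N)$. For fixed $j$, as $r\to0$, the operator and the smooth remainder in \eqref{eqn: split} converge along a subsequence. Their limits obey bounds that depend only on $p_j(0,\cdot)$ and $\beta$. So, if $r$ is small enough for each $j$, we obtain a bounded sequence of solutions with
\[
\|U_j\|_{1/j}=j^{-\beta}\qquad\text{and}\qquad\|U_j\|_\rho\le2\rho^\beta\quad\text{for }1/j\le\rho\le1.
\]
This is a blow-up sequence with $r_j=1/j$. A subsequence converges to a nonzero admissible entire pair $U_\infty$ of growth $\beta$ for $|\xi|^{2s}$.

Apply Lemma~\ref{lem: blowdown} to $U_\infty$, and fix $\beta''\in(\beta,2)$. If $j=j(m)$ grows fast enough, the radii $R_m/j$ and the normalizations $N_mj^{-\beta}$ define a blow-up sequence with exponent $\beta''$ that converges to a rotation of a model. To check the growth bound, let $\rho\ge R_m/j$. When $j\rho$ lies below a large constant depending on $m$, use the convergence to $U_\infty$. For larger $\rho$, use $\|U_j\|_\rho\le2\rho^\beta$.

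If the model is $H^\pm$, then Lemma~\ref{lem: compact}(iii) and Corollary~\ref{cor: interior} show that $0\notin\Gamma$ for large $m$. If the model is $H$, then Proposition~\ref{prop: graph} shows that the origin lies on the graph of $\gamma$, and it is regular by \eqref{eqn: start}. Both conclusions contradict our assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: signorini}]
Let $\mathcal D$ be the displacement-to-traction map of $D$. It is a real, classical, matrix-valued pseudodifferential operator of order $1$ on $\pa D$; see, for instance, \cite{NU}. Its principal symbol $\mathbf d(x,\xi)$ is Hermitian, and it is positive definite by Korn's inequality.

Since $F$ is smooth, $\mathcal D(u|_{\pa D})+\mu N$ is smooth on the given part of $\pa D$. Let $\mathcal D^{-1}$ be a real parametrix. Locally and modulo smooth functions,
\[
v=N\cdot\mathcal D^{-1}(\mu N)=:G\mu.
\]
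The scalar operator $G$ is real and classical of order $-1$, with principal symbol $N\cdot\mathbf d^{-1}N>0$. A real parametrix $P$ of $G$ therefore satisfies our hypotheses with $s=1/2$, and $(v,\mu)$ is a solution in any chart.

If the elasticity tensor is isotropic at $x_0$, then invariance under orthogonal maps fixing $N$ shows that $p(x_0,\xi)=c|\xi|$ in orthonormal coordinates. Finally, $p(x_0,\cdot)\in C^\infty(S^{n-1})$ depends continuously on the tensor at $x_0$.
\end{proof}

\end{document}
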